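\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[letterpaper,margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\BQ}{V_{\rm BQ}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corollaryA}{Corollary to Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem*{corollaryD}{Corollary to Theorem D}

\begin{document}

\title[Fatou components and the size of the Julia set]{Fatou components and the size of the Julia set for the dynamics of Painlev\'e~6}
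\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the group generated by the Vieta involutions of the cubic surface
$x^2+y^2+z^2+xyz=Ax+By+Cz+D$. Rebelo and Roeder showed that a non-empty Fatou set can coexist with a Julia set having interior, for parameters in a certain open set and outside countably many real hypersurfaces. We prove that, for all parameters, a Fatou component is either a component of the Bowditch set or a bounded rotation domain with infinite cyclic stabilizer. This removes the exceptional hypersurfaces, and gives coexistence on an explicit unbounded open set. We also prove that the Bowditch set is non-empty except on the Cayley cubic. Finally, we determine when the Julia set of a smooth surface has zero volume: this happens exactly when all fixed points of hyperbolic elements are real. In particular, the volume is positive for all non-real parameters, while coexistence fails for $A=B=C=0$, $D>4$.
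\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}
For $(A,B,C,D)\in\C^4$ let
\[
S=\{(x,y,z)\in\C^3: x^2+y^2+z^2+xyz=Ax+By+Cz+D\}.
\]
The involution $s_x(x,y,z)=(A-x-yz,y,z)$ and its analogues $s_y,s_z$ generate a group $\G^\pm\cong\Z/2*\Z/2*\Z/2$ of automorphisms of $S$. The maps $g_x=s_zs_y$, $g_y=s_xs_z$ and $g_z=s_ys_x$ generate a free subgroup $\G$ of index two, which gives the monodromy of the Painlev\'e~6 equation. A non-trivial element of $\G$ is \emph{parabolic} if it is conjugate to a power of $g_x$, $g_y$ or $g_z$, and \emph{hyperbolic} otherwise. The group $\G$ preserves
\[
\Omega=\frac{dx\wedge dy}{2z+xy-C},
\]
and volume always refers to $\Omega\wedge\overline\Omega$. It is finite on bounded sets, even if $S$ is singular. See \cite{CL} and \cite[Section 4]{RR} for these facts.

The parameters $(0,0,0,0)$ and $(0,0,0,4)$ are named after Markoff and Picard. The Dubrovin--Mazzocco parameters are $A=B=C=2a+4$, $D=-(a^2+8a+8)$, with $a\in(-2,2)$.

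\subsection{Fatou, Julia and Bowditch sets}
The \emph{Fatou set} $\F$ is the largest open set on which $\G$ is a normal family, convergence to infinity being allowed. Its complement is the \emph{Julia set} $\J$. The \emph{trace functions} are the functions $x\circ\gamma$, $y\circ\gamma$, $z\circ\gamma$ with $\gamma\in\G^\pm$. A point lies in the \emph{Bowditch set} $\BQ$ if no trace function takes a value in $[-2,2]$ there and if, for every $M$, only finitely many have modulus at most $M$. The set $\BQ$ is open and $\G$ acts properly discontinuously on it \cite{Bo,TWZ,MPT}. By Montel's theorem, $\BQ\subset\F$.

Our starting point is \cite[Theorem G]{RR}. Rebelo and Roeder construct an open set $\mathcal P\subset\C^4$ containing the Markoff and Dubrovin--Mazzocco parameters, and a countable union $\mathcal H$ of real algebraic hypersurfaces. They prove that on $\mathcal P\setminus\mathcal H$ both $\F$ and the interior of $\J$ are non-empty. Their set $\mathcal H$ contains all parameters for which $S$ is singular, including those around which $\mathcal P$ is built. We remove $\mathcal H$, and then examine how far the conclusion extends in $\C^4$.

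\subsection{Main results}

\begin{theoremA}
For arbitrary parameters, every component $V$ of $\F$ is of one of the following types.
\begin{itemize}
\item[(i)] $V$ is a component of $\BQ$.
\item[(ii)] $V$ is bounded and disjoint from $\BQ$. Its stabilizer in $\G$ is generated by one hyperbolic element, and a sequence of non-trivial powers of this element converges to the identity on $V$.
\end{itemize}
\end{theoremA}

\begin{corollaryA}
Suppose that $a_n,b_n\in\G$ converge to the identity on an open set $U\subset S$ and that $a_nb_n\ne b_na_n$ for all $n$. Then $U\subset\J$. Consequently \cite[Theorem G]{RR} holds for every parameter in $\mathcal P$.
\end{corollaryA}

Since $\J$ always contains a dense orbit \cite[Theorem A]{RR}, some orbit closure in the Markoff surface contains a neighborhood of the origin. This answers \cite[Question 2]{RR2}. The next result answers \cite[Question 5]{RR2}.

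\begin{theoremB}
The set $\BQ$, and hence $\F$, is non-empty whenever $(A,B,C,D)\neq(0,0,0,4)$.
\end{theoremB}

For the Picard parameters one has $\J=S$ \cite[Theorem D]{RR}. Now let
\[
\Delta(x,y)=(xy-C)^2-4(x^2+y^2-Ax-By-D)
\]
be the discriminant of the equation of $S$ with respect to $z$.

\begin{theoremC}
Suppose that there are integers $0<a<m$ and $0<b<n$ such that $x_0=2\cos(\pi a/m)$ and $y_0=2\cos(\pi b/n)$ satisfy
\begin{equation}\label{criterion}
4mn\,|\Delta(x_0,y_0)|<(4-x_0^2)(4-y_0^2).
\end{equation}
Then $\F\ne\emptyset$ and $\J$ has non-empty interior. This open condition holds if $|C^2+4D|<1$, whatever $A$ and $B$ are. It also holds for all real parameters such that $\Delta$ changes sign on $(-2,2)^2$.
\end{theoremC}

The last case includes $(0,0,0,D)$ for $0<D<4$, where $\Delta=(4-x^2)(4-y^2)+4D-16$. It also includes the Dubrovin--Mazzocco parameters, where $\Delta=(2-x)(2-y)\big((2+x)(2+y)-4a-8\big)$.

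One might hope that $\J$ has interior for all parameters. This is false. Call the parameters \emph{totally real} if every fixed point in $S$ of every hyperbolic element of $\G$ lies in $\R^3$.

\begin{theoremD}\
\begin{enumerate}
\item If the parameters are not totally real, then $\J$ has positive volume. This applies if $(A,B,C,D)\notin\R^4$, and if $\Delta$ takes a negative value on $[-2,2]^2$.
\item If the parameters are totally real and $S$ is smooth, then $S\setminus\BQ$ has zero volume. In particular $\F=\BQ$, and $\J$ has zero volume and empty interior.
\end{enumerate}
\end{theoremD}

Cantat proved that if the parameters are real and $S$ is smooth with connected real locus, then all bounded orbits of hyperbolic elements are real \cite[Theorem 5.1]{Ca}. Thus (2) applies to these surfaces, among which are those with parameters $(0,0,0,D)$, $D>4$. On them no sequence of non-trivial elements converges to the identity on an open set, which answers \cite[Question 6]{RR2} in the negative. For the punctured torus we get a complete statement.

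\begin{corollaryD}
For the parameters $(0,0,0,D)$, $D\in\C$, the Julia set has zero volume if and only if $D\in(4,+\infty)$.
\end{corollaryD}

\subsection{Strategy for the proofs of Theorems A and D}
We first show that a Fatou component outside $\BQ$ is bounded. If its stabilizer is not cyclic, a compact semisimple group acts on it. Intersection numbers force this group to have a fixed point, and we arrive at a free subgroup of $\G$ which is locally conjugate to a subgroup of ${\rm SU}(2)$. The set $\mathcal H$ was introduced in \cite{RR} to avoid this situation. We rule it out by changing the absolute value on the field of coefficients. The linearizing map then becomes entire, and its order of growth determines the multipliers.

Theorem D(1) rests on a count. Modulo the relevant twists, the points where one trace is $\delta$-close to $[-2,2]$ have volume $O(\delta^2)$, whereas certain configurations with two such traces have much larger volume. Inside $\F$ the second kind of configuration injects into the first. For Theorem D(2), potential theory shows that typical orbits outside $\BQ$ approach the real locus at a definite rate. This reduces the problem to a statement about real area.

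\subsection{Open problems}
We do not know whether components of type (ii) exist. Nor do we know whether positive volume can be replaced by non-empty interior in Theorem D(1). Finally, Theorem D does not cover singular totally real surfaces. The Picard parameters show that some restriction is needed in (2).

\subsection{Structure of the paper}
Section \ref{related} discusses earlier work, and Section \ref{basic} collects the basic estimates. Theorem B is proved in Section \ref{secB}, Theorem A in Sections \ref{secSU} and \ref{secA}, and Theorem C in Section \ref{secC}. Sections \ref{secreal} and \ref{secD} are devoted to Theorem D.

\section{Related works}\label{related}

The closest work is \cite{RR}, whose numbering we quote from the arXiv version. Theorem A replaces two conditional statements proved there: Theorem H, on unbounded components, and Theorem K, on bounded ones. From that paper we borrow the use of compact Lie groups, the idea of opposing recurrence to escape at infinity, and the commutator method, which goes back to Ghys \cite{Gh}. Theorem B was known for various real parameters \cite{TWZ,MPT}, and near the Dubrovin--Mazzocco parameters and the parameters $(0,0,0,D)$, $D\neq4$ \cite[Theorem E]{RR}.

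The estimates of Section \ref{basic} are variants of those of Bowditch \cite{Bo}, Tan--Wong--Zhang \cite{TWZ} and Maloni--Palesi--Tan \cite{MPT}; compare also \cite{Ca,CDM}. For the Markoff parameters, Bowditch and Ng--Tan \cite{NT} found open sets disjoint from $\BQ$. Recently Tan, Zhang and Zhang \cite{TZZ} gave a computer-assisted proof that, for these parameters, $\BQ$ is the quasi-Fuchsian locus. We do not use this result. Together with Theorem A, it shows that every unbounded Fatou component of the Markoff surface is quasi-Fuchsian.

Several ideas come from other subjects. Changing the absolute value is the device of Tits \cite{Ti}. The relation between order of growth and multiplier is classical for Poincar\'e functions, and is used for H\'enon maps in \cite{DL}. Expansions of the traces of $f^ng$ are familiar from marked length rigidity \cite{Ki}. Lemma \ref{transport} is a mass transport inequality, inspired by the theory of treeable equivalence relations \cite{Ad,Ga}.

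\section{Basic properties of $S$ and $\G$}\label{basic}

\subsection{The tree}
All words in $s_x,s_y,s_z$ are reduced, and are read in the order in which the letters are applied. A \emph{ray} is an infinite word. We regard $\G^\pm$ as a trivalent tree by joining $\gamma$ to $s\gamma$ for each letter $s$. Right multiplications are automorphisms of this tree.

A \emph{line} of type $x$ is a coset $X=\langle s_y,s_z\rangle\gamma$, and its trace function is $t_X=x\circ\gamma$. Lines of types $y$ and $z$ are defined likewise. Each vertex lies on one line of each type. Two distinct lines are disjoint or share one edge. For a non-empty word $w$, let $t_w$ be the coordinate of the map $w$ that is changed by its last letter. It is the trace function of the line whose nearest vertex to the identity is $w$.

Give weight $1$ to the three lines through the identity. Give the line of $t_w$ the sum of the weights of the other two lines through $w$, and denote this sum by $\deg w$. The coordinates of $w$ are polynomials of degree at most $\deg w$.

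A \emph{turn} is a block of three consecutive, pairwise distinct letters. A ray is \emph{irrational} if it has infinitely many turns; otherwise it eventually follows a line. The \emph{checkpoints} of a word or ray are the empty word and the initial subwords which end with a turn.

We use the standard identification $\gamma\mapsto M_\gamma$ of $\G^\pm$ with the level two subgroup of ${\rm PGL}(2,\Z)$ \cite{CL}. The tree is then dual to the Farey tessellation. Lines correspond to rational points of $\mathbb P^1(\R)$, with weight comparable to height, and irrational rays correspond to irrational points. Thus
\begin{equation}\label{degree}
\deg w\asymp\|M_w\|\asymp\deg w^{-1}.
\end{equation}
Let $d\omega$ be normalized Lebesgue measure on rays. The rays extending $w$ form a Farey interval $I_w$. If $w$ ends with a turn, the weights of the endpoints of $I_w$ differ by a factor at most $2$. In that case
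\begin{equation}\label{shadow}
|I_w|\asymp(\deg w)^{-2},
\end{equation}
and the M\"obius map which deletes $w$ from the rays in $I_w$ has uniformly bounded distortion.

A hyperbolic element $f$ is conjugate in $\G^\pm$ to a cyclically reduced word containing all three letters. We write $d(f)>1$ for the spectral radius of $M_f$.

\subsection{The conic fibrations}
Put
\[
c_y=\frac{2B-Cx}{4-x^2},\qquad c_z=\frac{2C-Bx}{4-x^2},\qquad P(x)=(4-x^2)(Ax+D-x^2)+B^2+C^2-BCx,
\]
and let $E_x$ be the finite set of roots of $(4-x^2)P(x)$. For $x=2\cos\theta\notin E_x$ choose $r$ with $r^2=P(x)/(4-x^2)^2$. The fiber of $S$ over $x$ is a smooth conic, parametrized by $\tau\in\C/2\pi\Z$. Direct substitution gives
\begin{equation}\label{twist}
y=c_y+2r\cos\tau,\quad z=c_z-2r\cos(\tau+\theta),\quad g_x(\theta,\tau)=(\theta,\tau+2\theta),\quad \Omega=d\theta\wedge d\tau.
\end{equation}

If $x\notin[-2,2]\cup E_x$, then $y$ and $z$ tend to infinity under both forward and backward iteration of $g_x$. Such points are dense, so any point with a bounded forward or backward $g_x$-orbit lies in $\J$. This applies when $x\in(-2,2)$. It also applies when $x\in E_x\setminus[-2,2]$, since the fiber is then the union of the two eigenlines of $g_x$ through $(c_y,c_z)$. The fibers over $\pm2$ lie in $\J$ because $\J$ is closed and $x$ is an open map.

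Define $E_y,E_z$ similarly, and let $E_X$ be the set corresponding to the type of $X$. Then
\[
\mathcal Z=\bigcup_X t_X^{-1}\big([-2,2]\cup E_X\big)
\]
is a subset of $\J$ of volume zero which contains the singular points of $S$. Put $\Sigma_X=t_X^{-1}([-2,2])$. By Montel's theorem,
\begin{equation}\label{fatou}
\F={\rm int}\Big(S\setminus\bigcup_X\Sigma_X\Big).
\end{equation}

\subsection{Dynamics near infinity}
The next lemma holds over any field with an absolute value which contains the parameters. We use the maximum norm. Fix $R\geq R_0=6+|A|+|B|+|C|$. The triangle inequality gives
\begin{equation}\label{flip}
|x|,|y|\ge R,\ \ |z|\le\max(|x|,|y|)\quad\Longrightarrow\quad |C-z-xy|\ge\tfrac12|xy|\geq\max(|x|,|y|),
\end{equation}
and similarly for the other coordinates. We say that $q$ \emph{escapes at} a non-empty word $w$ if all coordinates of $w(q)$ have modulus at least $R$, and $t_w(q)$ has the largest modulus. It escapes \emph{along} a word or ray if it escapes at an initial subword.

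\begin{lemma}\label{escape}\
\begin{itemize}
\item[(a)] If $q$ escapes at $v$, then it escapes at every word $w$ extending $v$, and
\[\log(|t_w(q)|/2)\ge\deg w/\deg v.\]
\item[(b)] For every $k$ there is $R'=R'(R,k)$ with the following property. Let $u,u'$ be words or rays with different first letters, such that each letter occurs among the first $k$ letters of $u$ or of $u'$. Then every $q\in S$ with $\|q\|\ge R'$ escapes within the first $k$ letters of $u$ or of $u'$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), apply \eqref{flip} at each new letter. The quantity $\log(|t|/2)$ is at least $1$ on the three lines through $v$. On each new line it is at least the sum of its values on the two retained lines. This gives the estimate.

For (b), suppose first that all coordinates of $q$ have modulus at least $R$. One of the two first letters leaves a largest coordinate unchanged, and \eqref{flip} applies to it. Otherwise, say $|z|<R$. Follow a word containing $s_z$ among its first $k$ letters, and stop just before the first $s_z$. The coordinate $z$ has not changed. The norm is still as large as we wish if $R'$ is large, because only finitely many polynomial automorphisms are involved. The equation of $S$ is monic in both $x$ and $y$, so both $|x|$ and $|y|$ are large. Now \eqref{flip} applies to $s_z$.
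\end{proof}

\begin{corollary}\label{proper}
If $X\ne Y$, then $(t_X,t_Y):S\to\C^2$ is proper, hence finite, open and surjective.
\end{corollary}

\begin{proof}
A bi-infinite geodesic with one end in $X$ and the other in $Y$ uses all three letters. We may assume that it passes through the identity. If $|t_X(q)|,|t_Y(q)|<R$, then $q$ escapes along neither half of it. Hence $\|q\|<R'$.
\end{proof}

\begin{lemma}\label{ends}
Let $q\notin\mathcal Z$. Suppose that distinct words $w_n$ converge to a ray $\omega$ and that $t_{w_n}(q)$ is bounded. Then $\omega$ is irrational, and $u(q)$ stays bounded as $u$ runs over the checkpoints of $\omega$. Such a ray exists for every $q\notin\mathcal Z\cup\BQ$.
\end{lemma}

\begin{proof}
Take $R$ larger than $\|q\|$ and $\sup|t_{w_n}(q)|$. Then $q$ escapes along no $w_n$, and therefore not along $\omega$.

Suppose that $\omega$ eventually follows a line $X$. By \eqref{twist}, the two coordinates other than $t_X$ tend to infinity along $\omega$. For large $n$, the word $w_n$ either stops at a distant vertex of $X$ or leaves $X$ at such a vertex. In the first case $t_{w_n}(q)$ is large, and in the second $q$ escapes by \eqref{flip}. So $\omega$ is irrational.

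If $u$ is a non-empty checkpoint, apply Lemma \ref{escape}(b) with $k=3$ to the point $u(q)$, the word $u^{-1}$ and the rest of $\omega$. Escape along $u^{-1}$ would give $\|q\|\ge R$. Hence $\|u(q)\|<R'$. The last assertion follows from the definition of $\BQ$ and the local finiteness of the tree.
\end{proof}

\section{Existence of Fatou components and proof of Theorem B}\label{secB}

\begin{proof}[Proof of Theorem B]
The change of variables $(x,y,z)\mapsto(-x,-y,z)$ replaces $(A,B)$ by $(-A,-B)$. As the parameters are not $(0,0,0,4)$, we may therefore assume that either $B\ne C$, or $B=C=0$ and $2A+D\ne4$.

Take $x=2\cosh\varepsilon$ with $\varepsilon>0$, and let $q$ be the point $\tau=0$ in \eqref{twist}. Along the line $X$ of type $x$ through the identity, the other coordinates take the values
\[
y_n=c_y+2r\cosh(2n\varepsilon),\qquad z_n=c_z-2r\cosh((2n+1)\varepsilon),\qquad n\in\Z.
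\]
Let $\varepsilon\to0$. If $B\ne C$, then $P(2)=(B-C)^2\neq0$, so $|r|\to\infty$. For a suitable sign of $r$ we also have $c_y/r\to2$ and $c_z/r\to-2$. In the other case $c_y=c_z=0$ and $r^2=(Ax+D-x^2)/(4-x^2)\to\infty$. In both cases we can fix $\varepsilon$ so that $x<3$ and $|y_n|,|z_n|\ge2|r|\ge R_0$ for all $n$.

By \eqref{flip}, the point $q$ escapes as soon as a word leaves $X$. So no trace lies in $[-2,2]$. Given $M\geq R_0$, the same holds with $R=M$ at all but finitely many vertices of $X$, because $|y_n|,|z_n|\to\infty$. In the finitely many remaining branches the traces tend to infinity by Lemma \ref{escape}(a). Thus $q\in\BQ$.
\end{proof}

\section{Ruling out ${\rm SU}(2)$}\label{secSU}

\begin{proposition}\label{noSU}
Let $H<\G$ fix a smooth point $p\in S$. Suppose that there are a local biholomorphism $\Phi:(\C^2,0)\to(S,p)$ and a homomorphism $\rho:H\to{\rm SU}(2)$ such that $\gamma\circ\Phi=\Phi\circ\rho(\gamma)$ for all $\gamma\in H$. Then $H$ is Abelian.
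\end{proposition}

\begin{proof}
Suppose not. The representation $\rho$ is faithful by the identity theorem, so $\rho(H)$ is a non-Abelian free group. It is therefore Zariski dense in ${\rm SL}_2$. All non-trivial elements of $H$ are hyperbolic, because they have an open set of bounded orbits. Fix such an element $f$ and an eigenvalue $\lambda$ of $\rho(f)$. It has modulus one and is not a root of unity.

\smallskip
\noindent\emph{Step 1: changing the absolute value.}
Let $k$ be the field generated over $\Q$ by the parameters and the coordinates of $p$. After a linear change of variables in $\C^2$, the map $D\Phi(0)$, and hence $\rho$, is defined over $k$. Write $\Phi=p+\sum_{j\geq1}P_j$, where $P_j:\C^2\to\C^3$ is homogeneous of degree $j$.

If $\sigma\in{\rm Aut}(\C/k)$, the formal map $\Phi^{-1}\circ\Phi^\sigma$ is tangent to the identity and commutes with $\rho(H)$, hence with ${\rm SL}_2$. There is no non-zero ${\rm SL}_2$-equivariant homogeneous map $\C^2\to\C^2$ of degree $j\ge2$, since the symmetric powers of $\C^2$ are irreducible. Thus $\Phi^\sigma=\Phi$, and all $P_j$ are defined over $k$.

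By \cite[Lemma 4.1]{Ti}, if an element of a finitely generated field has infinite multiplicative order, then it has absolute value different from $1$ under some embedding into a local field. So we may embed $k(\lambda)$ into $\K=\C$ or $\K=\C_\ell$, with $\ell$ prime, in such a way that $|\lambda|>1$, after replacing $\lambda$ by $\lambda^{-1}$ if needed. From now on we work over $\K$.

Let $|\rho(h)|\geq1$ denote the spectral radius of $\rho(h)$. Let $\varrho\in[0,\infty]$ be the infimum of those $a>0$ for which $\sum\|P_j\|r^j\le\exp(r^a)$ for all large $r$. Here $\|P_j\|$ is the largest modulus of a coefficient.

\smallskip
\noindent\emph{Step 2: if $h\in H$ and $|\rho(h)|>1$, then $\varrho\le\log d(h)/\log|\rho(h)|$.}
Let $e_+$ and $e_-$ be expanded and contracted eigenvectors of $\rho(h)$, and put $e(s)=e_++se_-$. By Zariski density there is $g\in H$ such that $\rho(g)e_+$ is proportional to $e(s_1)$ for some $s_1\neq0$. For large $N$ set $\gamma_0=h^N$ and $\gamma_1=gh^N$. On the disc $|s|\le2|s_1|$ we have
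\[
\rho(\gamma_i)e(s)=\Lambda_i(s)\,e(\sigma_i(s)),\qquad |\Lambda_i(s)|\ge\Lambda:=c\,|\rho(h)|^N>1,
\]
with $c>0$ independent of $N$. The M\"obius maps $\sigma_0$ and $\sigma_1$ send this disc into small disjoint discs around $0$ and $s_1$. Let $L$ be the orbit of $0$ under the semigroup they generate. Since $\sigma_0(0)=0$, we have $L=\sigma_0(L)\cup\sigma_1(L)$.

Put $m_j=\sup_{s\in L}\|P_j(e(s))\|$ and $m(r)=\sum_{j\geq1}m_jr^j$. Let $Q$ be a polynomial with non-negative coefficients and $Q(0)=0$ which majorizes both maps $v\mapsto\gamma_i(p+v)-p$. By \eqref{degree} we can take $2\leq\deg Q=O(d(h)^N)$. The identity
\[
\Phi\big(t\,e(\sigma_i(s))\big)=\gamma_i\Big(\Phi\big(t\,e(s)/\Lambda_i(s)\big)\Big)
\]
gives the coefficientwise inequality
\begin{equation}\label{majorant}
m(r)\le Q(m(r/\Lambda)).
\end{equation}

The same inequality holds for the truncation $m^J$ of $m$ at degree $J$. Choose $j_0$ with $Q(1)\Lambda^{-j_0}\le1/2$. As long as $m^J(r)\le1$, we get
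\[
m^J(r)\le Q(1)\big(m^{j_0}(r)+\Lambda^{-j_0}m^J(r)\big),\qquad\text{so}\qquad m^J(r)\le2Q(1)m^{j_0}(r).
\]
Take $r_0>0$ with $2Q(1)m^{j_0}(r_0)<1$. By continuity in $r$ we have $m^J(r_0)<1$ for all $J$. Iterating \eqref{majorant} now shows that $m$ is entire, of order at most $\log\deg Q/\log\Lambda$.

It remains to compare $\|P_j\|$ with $m_j$. Consider the $2^n$ points $\sigma_{i_1}\cdots\sigma_{i_n}(0)$, where $j<2^n\le2j$. There is $\kappa\in(0,1)$, independent of $n$, such that two points whose indices first differ at place $l$ are at distance at least $\kappa^l$. The product of the distances from one point to all the others is thus at least $\prod_l\kappa^{l2^{n-l}}\ge\kappa^{4j}$. Lagrange interpolation gives $\|P_j\|\le c_N^{\,j}m_j$ for some constant $c_N$. Hence $\varrho\le\log\deg Q/\log\Lambda$, and we let $N\to\infty$.

\smallskip
\noindent\emph{Step 3: we have $0<\varrho<\infty$, and}
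\begin{equation}\label{spectrum}
\log d(h)=\varrho\log|\rho(h)|\qquad\text{\emph{for all }}h\in H\setminus\{{\rm id}\}.
\end{equation}
By Step 2 applied to $f$, the map $\Phi:\K^2\to S(\K)$ is entire and $\varrho<\infty$. Being non-constant, it is unbounded. Write $h=w^{-1}uw$ with $u$ cyclically reduced, and choose $v$ such that $w(\Phi(v))$ has large norm. Apply Lemma \ref{escape} to $u$ and $u^{-1}$. For one choice of sign it gives
\[
\log\|h^{\pm n}(\Phi(v))\|\ge c\,d(h)^n
\]
for some $c>0$ and all large $n$. The left side is $\log\|\Phi(\rho(h)^{\pm n}v)\|=O\big((n|\rho(h)|^n)^{a})$ for every $a>\varrho$. Thus $1<d(h)\le|\rho(h)|^\varrho$. Step 2 gives the opposite inequality.

\smallskip
\noindent\emph{Step 4: the contradiction.}
Choose $g\in H$ not commuting with $f$, and put $d=d(f)$. For suitable lifts to ${\rm SL}(2,\Z)$,
\[
\tr\rho(f^ng)=\alpha\lambda^n+\beta\lambda^{-n},\qquad \tr(M_f^nM_g)=\alpha'd^n+\beta'd^{-n}.
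\]
Here $\alpha,\beta$ are the diagonal entries of $\rho(g)$ in an eigenbasis of $\rho(f)$, and similarly for $\alpha',\beta'$. All $f^ng$ are hyperbolic, so $\alpha'\ne0$. Then $\alpha\ne0$ by \eqref{spectrum}.

Neither pair of matrices has a common eigenvector. Indeed, one common eigenvector would give a second one, by orthogonality in ${\rm SU}(2)$ and by Galois conjugation in ${\rm SL}(2,\Z)$, and then $f$ and $g$ would commute. Hence $\alpha\beta\ne1$ and $\alpha'\beta'\ne1$.

For large $n$, the dominant eigenvalue of $\rho(f^ng)$ is $\alpha\lambda^n\psi(\lambda^{-2n})$. The analytic germ $\psi(\zeta)$ is defined by $\psi(0)=1$ and $\alpha\psi+\zeta/(\alpha\psi)=\alpha+\beta\zeta$, so that $\psi'(0)=(\alpha\beta-1)/\alpha^2\neq0$. A similar formula holds for $d(f^ng)$. Substitute both into \eqref{spectrum}. The terms linear in $n$ and the constant terms must cancel, which leaves
\begin{equation}\label{second}
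\varrho\log|\psi(\lambda^{-2n})|\sim c'd^{-2n},\qquad c'=(\alpha'\beta'-1)/\alpha'^2\in\R\setminus\{0\}.
\end{equation}

If $\K=\C_\ell$, the left side vanishes for large $n$. So $\K=\C$. If $\lambda^2$ were not real, the left side would take both signs infinitely often, because $\psi'(0)\ne0$. So $\lambda^2$ is real. Let $j\geq1$ be the order of vanishing at $0$ of the real analytic function $\log|\psi|$ on the real axis. By \eqref{second} it is finite and $|\lambda|^j=d$. Therefore
\[
\lambda^{4j}+\lambda^{-4j}=d^4+d^{-4}=\tr M_f^4,
\]
which is an integer greater than $2$. This identity holds in $k(\lambda)$. It is impossible, since $\lambda$ has modulus one under the original embedding.
\end{proof}

\section{Classification of Fatou components and proof of Theorem A}\label{secA}

Let $V$ be a Fatou component not contained in $\BQ$, and let $\G_V$ be its stabilizer in $\G$.

\begin{lemma}\label{recurrent}
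The component $V$ is disjoint from $\BQ$, and a sequence of non-trivial elements of $\G_V$ converges to the identity on $V$.
\end{lemma}

\begin{proof}
Take $p\in V\setminus\BQ$. Lemma \ref{ends} gives distinct $\gamma_n\in\G^\pm$ with $\gamma_n(p)$ bounded. Composing with $s_x$ if necessary and passing to a subsequence, we may assume that $\gamma_n\in\G$ and that $\gamma_n$ converges to a holomorphic map $h:V\to S$. In particular no point of $V$ lies in $\BQ$.

As the $\gamma_n$ preserve volume, $h$ is not constant. Choose $q$ such that $h(q)$ is a smooth point of $S$. Near $q$ we have $h^*\Omega=\Omega$, so $h$ is locally invertible, and $\gamma_n^{-1}$ converges to its local inverse. Hence $\gamma_n^{-1}\gamma_{n+1}$ converges to the identity near $q$. These elements stabilize $V$ for large $n$. By normality they converge to the identity on all of $V$.
\end{proof}

\begin{lemma}\label{bounded}
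The component $V$ is bounded.
\end{lemma}

\begin{proof}
Consider the sequences of distinct elements $\eta_n\in\G_V$ such that $\eta_n(q)$ is bounded for every $q\in V$. Let $\Xi$ be the set of their limit rays. It is non-empty by Lemma \ref{recurrent}, and consists of irrational rays by Lemma \ref{ends}. It is invariant under right multiplication by $\G_V$.

If $\Xi$ were a single ray, then $\G_V$ would fix an irrational point of $\mathbb P^1(\R)$ and would be cyclic. But then a suitable subsequence from Lemma \ref{recurrent} and the sequence of its inverses would have different limits. So $\Xi$ contains two rays.

Let $w$ be a vertex on the geodesic joining them. For $q\in V$, Lemma \ref{escape}(a) shows that $w(q)$ escapes along neither half of this geodesic. By Lemma \ref{escape}(b), the set $w(V)$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem A]
A Fatou component contained in $\BQ$ is of type (i). Otherwise the two lemmas apply. Since $V$ is bounded, \eqref{twist} shows that $\G_V$ has no parabolic element. It remains to prove that the free group $\G_V$ is Abelian. Suppose it is not.

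The closure $G$ of the stabilizer of a bounded Fatou component in ${\rm Aut}(V)$ is a compact Lie group. This is \cite[Lemma 11.1]{RR}, which holds for all parameters. Let $G_0$ be its identity component. Then $\G_V\cap G_0$ has finite index in $\G_V$, so its commutator subgroup $H$ is non-Abelian. It lies in the compact connected semisimple group $G'=[G_0,G_0]$.

The component $V$ is contained in the smooth affine surface $S^\circ=S\setminus x^{-1}(E_x)$. Each set $S^\circ\setminus\Sigma_X$ is the preimage of a planar domain under a holomorphic function, and is thus locally pseudoconvex. This property passes to the interior of an intersection, hence to $V$ by \eqref{fatou}. A locally pseudoconvex domain in a Stein manifold is Stein \cite{DG}. Averaging over $G'$, we obtain a smooth, invariant, strictly plurisubharmonic exhaustion of $V$.

Let $O$ be the $G'$-orbit of a minimum of this function. The Hessian vanishes on the tangent spaces of $O$, so these contain no complex line. Thus $O$ is a totally real submanifold, of dimension at most $2$. Its fundamental group is finite, because $G'$ is compact and semisimple. So $O$ is a point, a sphere or a projective plane.

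In the last two cases, multiplication by $i$ identifies the tangent and normal bundles of $O$. Hence $O$ has non-zero self-intersection, with coefficients in $\Q$ for the sphere and in $\Z/2$ for the projective plane. The surfaces $g_x^n(O)\subset S^\circ$ are pairwise disjoint, since no non-trivial power of $g_x$ stabilizes $V$. Their homology classes are therefore linearly independent. This is impossible, as the homology of $S^\circ$ is finite dimensional.

So $O$ is a point. By Bochner's theorem the action of $G'$ is holomorphically linearizable there. It preserves $\Omega$, so its linear part is conjugate into ${\rm SU}(2)$. This contradicts Proposition \ref{noSU}.
\end{proof}

\begin{proof}[Proof of the Corollary to Theorem A]
If a Fatou component meets $U$, it is stabilized by $a_n$ and $b_n$ for large $n$. Proper discontinuity excludes type (i), and non-commutativity excludes type (ii). For every parameter in $\mathcal P$, \cite[Theorem F]{RR} provides such pairs on the open set $U$ of \cite[Theorem G]{RR}. For the Markoff parameters this set is a neighborhood of the origin.
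\end{proof}

\section{Julia sets with interior and proof of Theorem C}\label{secC}

We use the following result, which is \cite[Proposition 8.3]{RR} together with its proof. There is a universal $\varepsilon_0>0$ with this property. Suppose that two non-commuting elements of $\G$ fix $q\in\C^3$, and that their derivatives at $q$ are $\varepsilon_0$-close to the identity in some linear coordinates. Then their iterated commutators contain non-commuting pairs which converge to the identity near $q$. If $q\in S$, the Corollary to Theorem A then shows that $q$ is interior to $\J$.

\begin{proof}[Proof of Theorem C]
The Picard parameters do not satisfy \eqref{criterion}, so $\F\ne\emptyset$ by Theorem B.

Let $F=x^2+y^2+z^2+xyz-Ax-By-Cz-D$, and choose $q=(x_0,y_0,z_0)\in S$. On the plane $x=2\cos\theta$, consider the affine vector field $\xi=(0,F_z,-F_y)$. Its flow has period $\pi/\sin\theta$, and $g_x$ is its flow at time $-\theta/\sin\theta$. One checks this by comparing linear parts at the common fixed point $(c_y,c_z)$. Thus $g_x^m$ is the flow at time $(\pi a-m\theta)/\sin\theta$. It fixes $q$, and differentiation gives
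\[
Dg_x^m(q)={\rm Id}+v\otimes dx,\qquad v=\frac{2m}{4-x_0^2}\,(0,F_z,-F_y).
\]
By cyclic symmetry $g_y^n$ fixes $q$ and
\[
Dg_y^n(q)={\rm Id}+v'\otimes dy,\qquad v'=\frac{2n}{4-y_0^2}\,(-F_z,0,F_x).
\]
On $S$ we have $F_z^2=\Delta$. So \eqref{criterion} says that $\mu=dy(v)\,dx(v')$ satisfies $|\mu|<1$.

If $\mu=0$, both $v$ and $v'$ are parallel to the $z$-axis. Rescaling $z$ makes both derivatives as close to the identity as we wish, and the quoted result applies to $g_x^m$ and $g_y^n$.

If $\mu\ne0$, both derivatives fix the $z$-axis pointwise. They act on the complementary plane spanned by $v,v'$, in a suitable basis, by
\[
\begin{pmatrix}1&1\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\\mu&1\end{pmatrix}.
\]
By Shimizu's lemma \cite{Sh}, these matrices generate a non-discrete group when $0<|\mu|<1$. The group is Zariski dense, so the Lie algebra of its closure spans $\mathfrak{sl}_2(\C)$ over $\C$ and is not Abelian. The group therefore contains non-commuting pairs arbitrarily near the identity, and the quoted result applies again.

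For $m=n=2$, condition \eqref{criterion} reads $|C^2+4D|<1$. Finally, suppose that $\Delta$ is real and changes sign on $(-2,2)^2$. Choose two points of opposite signs with coordinates in $2\cos(\pi\Q)$, and join them by a horizontal and a vertical segment. Up to exchanging $x$ and $y$, we find a zero $(2\cos(\pi a/m),2\cos\pi\beta)$ of $\Delta$ in the open square. If $\beta$ is rational, we are done. Otherwise take convergents $b/n$ of $\beta$. The left side of \eqref{criterion} is then $O(1/n)$, while the right side has a positive limit.
\end{proof}

\section{Totally real parameters}\label{secreal}

We shall see that total reality is equivalent to the condition
\begin{equation}\label{real}
\Sigma_X\cap\Sigma_Y\subset\R^3\qquad\text{for all lines }X\ne Y.
\end{equation}
If \eqref{real} holds, both points of $S$ above any $(x,y)\in[-2,2]^2$ are real. The parameters are then real, and $\Delta\ge0$ on this square.

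Define $\ell(2\cos\theta)=|\im\theta|$. This is the Green function of $[-2,2]$, and $\ell(t)\ge\log(|t|/2)$.

\begin{lemma}\label{bernstein}
Assume \eqref{real}. For every $M$ there is $c_M$ with the following property. If $u,u'$ are words with different first letters and $u$ begins with a turn, then every $q\in S$ with $\|q\|\le M$ satisfies
\[
\|\im q\|\le c_M\left(\frac{\ell(t_u(q))}{\deg u}+\frac{\ell(t_{u'}(q))}{\deg u'}\right).
\]
\end{lemma}

\begin{proof}
Let $\varphi(t,t')$ be the maximum of the plurisubharmonic function $\|\im q\|$ on the fiber of $(t_u,t_{u'})$ over $(t,t')$. By Corollary \ref{proper}, $\varphi$ is continuous and plurisubharmonic on $\C^2$. By \eqref{real} it vanishes on $[-2,2]^2$.

Put $a=\frac18\deg u$ and $a'=\frac18\deg u'$. Lemma \ref{escape} with $R=R_0$ and $k=3$ shows that $\varphi\le R'$ on $\{\ell<a\}\times\{\ell<a'\}$. Apply the maximum principle first in $t$, for $t'\in[-2,2]$, and then in $t'$. On this product we obtain
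\[
\varphi(t,t')\le R'\big(\ell(t)/a+\ell(t')/a'\big).
\]
Outside the product the sum in parentheses is at least $1$, and we use $\|\im q\|\le M$.
\end{proof}

\begin{lemma}\label{equivalent}
The parameters are totally real if and only if \eqref{real} holds.
\end{lemma}

\begin{proof}
Assume \eqref{real}. A hyperbolic element is conjugate, by a real map, to a cyclically reduced word $u$ beginning with a turn. Apply Lemma \ref{bernstein} to $u^n$ and $u^{-n}$ at a fixed point, and let $n\to\infty$. The fixed point is real.

Conversely, assume total reality. Suppose that $t_X(q)$ and $t_Y(q)$ lie in $(-2,2)\cap2\cos(\pi\Q)$. As in Section \ref{secC}, $q$ is then fixed by two parabolic elements, one preserving $X$ and the other $Y$. The group they generate contains a hyperbolic element, so $q$ is real. Such points are dense in $\Sigma_X\cap\Sigma_Y$ because $(t_X,t_Y)$ is open.
\end{proof}

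\begin{lemma}\label{transverse}
Suppose that \eqref{real} fails. After permuting the coordinates and the parameters, let $X$ be the line of type $x$ through the identity. Then there are a line $Y\ne X$ and a point $q_0$ at which
\[
x\in(-2,2)\setminus E_x,\qquad t_Y\in(-2,2),\qquad \partial t_Y/\partial\tau\notin\R.
\]
\end{lemma}

\begin{proof}
Suppose that there is no such point for any of the three coordinates. Fix $x\in(-2,2)\setminus E_x$ and $Y\neq X$. On the fiber over $x$, the function $t_Y$ is proper and surjective, by Corollary \ref{proper}. By assumption, each regular arc of $\{t_Y\in(-2,2)\}$ lies on a circle $\im\tau=b$. By analyticity $t_Y$ is real on that whole circle.

Take first $t_Y=y$. By \eqref{twist}, $c_y$ is real and $re^{-b}=\bar re^b$. So $b=0$ and $r$ is real. As this holds for infinitely many $x$, the parameters are real, and the circle $\im\tau=0$ consists of real points.

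Now let $Y$ be arbitrary. The function $t_Y$ is real on $\im\tau=0$. If it were real on a second circle, reflection would make it doubly periodic, hence constant. So all points of the fiber with $t_Y\in(-2,2)$ are real. Since $(x,t_Y)$ is open, $\Sigma_X\cap\Sigma_Y\subset\R^3$. The same holds for the other two lines through the identity, and $\G^\pm$ preserves $\R^3$. This gives \eqref{real}, a contradiction.
\end{proof}

\section{Volume of the Julia set and proof of Theorem D}\label{secD}

\subsection{Positive volume}
Let $X$, $Y$ and $q_0$ be as in Lemma \ref{transverse}.

\begin{lemma}\label{transport}
There is a constant $c_1$ with the following property. Let $\delta>0$, and let $W\subset S$ be a measurable set meeting each $g_x$-orbit at most once. Suppose that for every $q\in W$ there is $n\ge1$ such that $\ell(t_Y(q))<\delta$ and $\ell(t_Y(g_x^n(q)))<\delta$. Then $\vol(W\cap\F)\le c_1\delta^2$.
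\end{lemma}

\begin{proof}
Let $\iota\in\{x,y,z\}$ be the type of $Y$. By \eqref{twist}, $g_\iota$ has a fundamental domain $\mathcal M$ in $\{0<\ell(\iota)<\delta,\ \iota\notin E_\iota\}$, given in the corresponding coordinates by
\[
0\le{\rm Re}\,\theta<2\pi,\qquad 0<\im\theta<\delta,\qquad 0\le\im\tau<2\im\theta.
\]
Its volume is $c_1\delta^2$. It suffices to inject $W\cap\F$ into $\mathcal M$ by a measurable map which is piecewise given by elements of $\G$.

Discard the null set of points with non-trivial stabilizer. Each $\G$-orbit is then the set of even vertices of a copy of the tree. We give each orbit in $\F$ a \emph{root}, which is a vertex or an end of its tree. On $\BQ$, take the vertex lying in a fixed measurable fundamental domain. For each orbit of components of type (ii), choose a representative $V$ and a generator $f$ of $\G_V$. Take as root the end defined by the vertices $f^n(q)$, $n\to+\infty$, where $q$ is any point of the orbit in $V$. By Theorem A, roots are now defined measurably on all these orbits.

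Let $q\in W\cap\F$, viewed as the identity vertex of its tree, and take the least $n$ as in the statement. The lines $Y$ and $Yg_x^n$ are at the same distance $k\ge0$ from $X$. Their projections to $X$ are vertices or edges, and differ by a translation of length $2n$, so they are disjoint. Hence one of them does not contain the projection of the root. Let $Y^*$ be the corresponding line, preferring $Y$ if both qualify. Send $q$ to the unique even vertex of $Y^*$ lying in $\mathcal M$.

The image determines the orbit, its root and $Y^*$. On the geodesic from the root to $Y^*$, the vertex at distance $k$ from $Y^*$ lies on $X$. Only one line of type $x$ passes through this vertex, so the image determines $X$, and hence the $g_x$-orbit of $q$. Thus it determines $q$.
\end{proof}

\begin{proof}[Proof of Theorem D(1)]
By Lemma \ref{equivalent}, condition \eqref{real} fails, so Lemma \ref{transverse} applies. The two cases listed in the theorem follow from the remark after \eqref{real}. We construct sets $W$ as in Lemma \ref{transport} with $\vol(W)/\delta^2$ arbitrarily large.

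Write $\theta=\alpha+i\beta$ and $\tau=a+ib$, with $q_0=(\alpha_0,a_0+ib_0)$. Since $\partial t_Y/\partial\tau$ is not real, the set $\{\im t_Y=0\}$ is locally a real analytic graph $a=h(\alpha,\beta,b)$. It is defined for $|\alpha-\alpha_0|,|\beta|,|b-b_0|\le2\eta$, for some $\eta>0$. Near this graph $\ell(t_Y)=O(|a-h|)$.

Take coprime integers $m,n$ with $n\ge n_0$ and $|\pi m/n-\alpha_0|<\eta$. For $n_0$ large, the equation
\[
2n\alpha-2\pi m=h(\alpha,\beta,b+2n\beta)-h(\alpha,\beta,b)
\]
has, by contraction, a unique solution $\alpha=\alpha_{m,n}(\beta,b)$. It is real analytic on
\[
\Pi_n=\{|\beta|<\eta/(2n),\ |b-b_0|<\eta\},
\]
and $\alpha_{m,n}(0,b)=\pi m/n$. The equation says that $g_x^n$ sends the corresponding point of the graph back to the graph. Define $W_{m,n}$ by
\[
\frac{\eta}{4n}\le\beta\le\frac{\eta}{3n},\qquad |b-b_0|\le\frac\eta8,\qquad |\alpha-\alpha_{m,n}(\beta,b)|\le\frac{c\delta}n,\qquad |a-h(\alpha,\beta,b)|\le c\delta.
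\]
For small $c>0$, independent of $m$, $n$ and $\delta$, both $\ell\circ t_Y$ and $\ell\circ t_Y\circ g_x^n$ are less than $\delta$ on $W_{m,n}$. By \eqref{twist}, the volume of $W_{m,n}$ is a constant multiple of $\delta^2/n^2$. Coprime pairs have positive density in any sector. Hence there is $c_2>0$ such that, for large $N$,
\[
\sum_{n_0\le n\le N}\sum_m\vol(W_{m,n})\ge c_2\delta^2\log N.
\]

Fix $N$ and let $\delta\to0$. We claim that $g_x^j(W_{m,n})\cap W_{m',n'}$ has volume $o(\delta^2)$, unless $(m,n)=(m',n')$ and $j=0$. The intersection is empty unless $|2j\beta|\le\eta/4$, which forces $|j|\le n/2$. For fixed $(\beta,b)$, its slice has area $O(\delta^2)$. The slice is empty for small $\delta$ unless
\[
\alpha:=\alpha_{m,n}(\beta,b)=\alpha_{m',n'}(\beta,b+2j\beta),\qquad h(\alpha,\beta,b)+2j\alpha-h(\alpha,\beta,b+2j\beta)\in2\pi\Z.
\]
If these equations hold only on a null set, the claim follows by dominated convergence. Otherwise, by analyticity, they hold on the whole convex open set where $(\beta,b)\in\Pi_n$ and $(\beta,b+2j\beta)\in\Pi_{n'}$. Evaluating at $(0,b_0)$ gives $m/n=m'/n'$ and $jm/n\in\Z$. So $(m,n)=(m',n')$ and $n$ divides $j$, whence $j=0$. This proves the claim.

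Delete these finitely many intersections from $\bigcup W_{m,n}$. The remaining set $W$ satisfies the hypotheses of Lemma \ref{transport}. Therefore
\[
\vol(W\cap\J)\ge(c_2\log N-c_1-o(1))\,\delta^2,
\]
which is positive if we take $N$ large and then $\delta$ small.
\end{proof}

\subsection{Zero volume}
Assume now that $S$ is smooth and that the parameters are totally real, so that \eqref{real} holds. The real locus $S(\R)$ carries the smooth invariant area $|\Omega|$. For a word or ray $w$, define the compact set
\[
L_w(M)=\{q\in S:\ \|u(q)\|\le M\text{ for every checkpoint $u$ of }w\}.
\]
Let $\mathcal R$ be the set of irrational rays which begin with a turn. Let $\mathcal W_n$ be the set of words which begin and end with a turn and contain exactly $n$ turns. It is invariant under $w\mapsto w^{-1}$. Every $\omega\in\mathcal R$ has exactly one initial subword $\omega_n$ in $\mathcal W_n$.

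\begin{lemma}\label{areazero}
For every $M$ and almost every $\omega\in\mathcal R$, the set $L_\omega(M)\cap S(\R)$ has area zero.
\end{lemma}

\begin{proof}
Take $R>\max(M,R_0)$ in the definition of escape. For $\varepsilon\geq0$, let $T_\varepsilon$ be the set of $q\in S(\R)$ with $\|q\|\le M$ having the following property: for some letter $s$, the rays which do not begin with $s$ and along which $q$ escapes have measure at most $\varepsilon$.

Fix $\varepsilon>0$ and $q\in S(\R)$, and let $\mathcal R(q)=\{\omega\in\mathcal R:q\in L_\omega(M)\}$. The point $q$ escapes along no ray of $\mathcal R(q)$. For almost every $\omega\in\mathcal R(q)$, the density of $\mathcal R(q)$ in $I_{\omega_n}$ tends to $1$. By bounded distortion, $\omega_n(q)\in T_\varepsilon$ for large $n$. Fatou's lemma and the invariance of area give
\[
\int_{\mathcal R}\area\big(L_\omega(M)\cap S(\R)\big)\,d\omega\le\liminf_n\int_{\mathcal R}\area\big(\omega_n^{-1}(T_\varepsilon)\big)\,d\omega\le\area(T_\varepsilon).
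\]
The sets $T_\varepsilon$ decrease to $T_0$ as $\varepsilon\to0$. It remains to prove that $T_0$ has area zero.

Let $q\in T_0$, with letter $s$. Escape at a word $w$ implies escape along all of $I_w$, so $q$ escapes along no ray which does not begin with $s$. By Lemma \ref{escape}(b), $\gamma(q)$ is bounded over the half-tree of words $\gamma$ not beginning with $s$. Hence $t_Y(q)\in[-2,2]\cup E_Y$ for every line $Y$ in this half-tree. Choose such a line $X$ of type $x$, and a vertex $\gamma\in X$. All but at most two of the lines meeting $X$ lie in the half-tree.

Level sets of trace functions have area zero in $S(\R)$, so we may discard countably many of them. We may then assume that $\gamma(q)$ has coordinate $x=2\cos\theta\in(-2,2)\setminus E_x$ with $\theta/\pi$ irrational, and that $y(g_x^n\gamma(q))\in[-2,2]$ for all large $n$. By \eqref{twist}, these values are dense in $[c_y-2|r|,c_y+2|r|]$, which is the range of $y$ on the real points of the fiber. By \eqref{real}, this range contains $[-2,2]$. Thus
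\[
c_y(x)=0\qquad\text{and}\qquad P(x)=(4-x^2)^2.
\]
These equations hold identically only for the Picard parameters, for which $S$ is singular. So $t_X(q)$ lies in a finite set, and $T_0$ has area zero.
\end{proof}

\begin{proof}[Proof of Theorem D(2)]
Put $L(M)=\bigcup_{\omega\in\mathcal R}L_\omega(M)$. By Lemma \ref{ends}, every point outside $\mathcal Z\cup\BQ$ has an image under $\G^\pm$ in $L(M)$ for some integer $M$. It suffices to prove that $L(M)$ is null.

Let $q\in L_\omega(M)$ and $w=\omega_n$. Each non-empty checkpoint of $w^{-1}$, seen as a vertex on the path of $w$, is at distance $3$ from a checkpoint of $w$. So $w(q)\in L_{w^{-1}}(M')$, where $M'\geq M$ depends only on $M$. Apply Lemma \ref{bernstein} at $w(q)$, with $u=w^{-1}$ and $u'=\omega_jw^{-1}$. Both trace values have modulus at most $M$. Letting $j\to\infty$, we get
\[
\|\im w(q)\|\le c/\deg w^{-1},
\]
with $c$ depending only on $M$.

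Set $N_u=L_u(M')\cap\{\|\im q\|\le c/\deg u\}$. We have shown that $L(M)\subset\bigcup_{u\in\mathcal W_n}u(N_u)$ for every $n$. By invariance of volume and \eqref{shadow}, the outer volume of $L(M)$ is at most
\begin{equation}\label{final}
\sum_{u\in\mathcal W_n}\vol(N_u)\asymp\int_{\mathcal R}(\deg\omega_n)^2\vol(N_{\omega_n})\,d\omega.
\end{equation}

Since $S$ is smooth, a bounded part of $S\cap\{\|\im q\|\le\delta\}$ lies, for small $\delta$, in a tube of radius $O(\delta)$ around $S(\R)$. This tube has volume $O(\delta^2)$, so the integrand is uniformly bounded. The compact sets $N_{\omega_n}$ decrease to $L_\omega(M')\cap S(\R)$. They are thus eventually contained in the part of the tube lying over any given neighborhood of that set. Consequently the upper limit of the integrand is at most a constant times $\area(L_\omega(M')\cap S(\R))$. By Lemma \ref{areazero} this vanishes almost everywhere. So \eqref{final} tends to zero, by dominated convergence.

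Hence $S\setminus\BQ$ has zero volume. In particular $\BQ$ is dense, so there is no component of type (ii), and $\F=\BQ$.
\end{proof}

\end{document}
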